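\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\rn}{{\mathbf R}^n}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\wh}{\widehat}
\newcommand{\cq}{\mathcal Q}
\newcommand{\ch}{\mathcal H}
\newcommand{\cd}{\mathcal D}

\begin{document}

\title[A maximal dyadic sum operator without trees]
{$L^p$ bounds for a maximal dyadic sum operator, without trees}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 42A20. Secondary 42B20}

\keywords{Carleson's operator, wave packets, Bellman functions}

\begin{abstract}
We give a short proof of the theorem of Grafakos, Tao, and Terwilleger
that the dyadic model of Carleson's operator on $\rn$ is bounded on $L^p$
for all $1<p<\infty$. We pose two minimization problems at every point and
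every scale. Their values increase on average when the scale is doubled,
and the increments control the wave packet coefficients. The proof uses no
trees, stopping times, exceptional sets, maximal functions, or singular
integral estimates.
\end{abstract}

\maketitle

\section{The theorems of Carleson and Hunt}\label{s1}

Almost everywhere convergence of Fourier series was established by Carleson
\cite{carleson} for functions in $L^2$ and by Hunt \cite{hunt} for functions
in $L^p$, $1<p<\infty$. On the line, the underlying fact is the $L^p$
boundedness of
$$
\mathcal C(f)(x)=\sup_{R>0}\bigg|\int_{|\xi|\le R}\wh f(\xi)
e^{2\pi i x\xi}\,d\xi\bigg| .
$$
A second proof is due to C. Fefferman \cite{fefferman}. In a third, Lacey and
Thiele \cite{LT} reduced matters to a discrete sum of wave packets and
obtained a weak type $(2,2)$ bound for it. Pramanik and Terwilleger \cite{PT}
carried this bound over to $\rn$, and Grafakos, Tao, and Terwilleger
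\cite{GTT} proved that the discrete sum is bounded on $L^p(\rn)$ for all
$1<p<\infty$. Their argument takes a mass lemma, an energy lemma, and a tree
estimate from \cite{LT}, \cite{PT}. To these it adds an estimate for the tiles
inside an exceptional set and a localized energy bound, which is proved by a
Calder\'on-Zygmund decomposition.

Later treatments, such as \cite{lacey}, \cite{demeter}, \cite{DF}, \cite{DP},
also sort the tiles into trees. The shortest proof of the Carleson-Hunt theorem
that we know is the recent one of Fragkos and Krause \cite{FK}. It works
directly with the continuous operator on the line, rather than with sums over
arbitrary sets of tiles in $\rn$, and it gives the weak type constant
$O(p+p')$, which we do not attempt to match. It combines a greedy selection of
frequencies and a $TT^*$ estimate with an iterated stopping time, the $L^2$ and
BMO bounds for the maximally truncated Hilbert transform, and the inequalities
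of John-Nirenberg and Fefferman-Stein.

In this note we prove the theorem of \cite{GTT}, in every dimension and for
every exponent, without any of this machinery. We exhibit two families of
functions $B_t$ that satisfy $B_{2t}\ge P_tB_t+\text{(gain)}$, where $P_t$ is
the Poisson semigroup. In each case the inequality is checked by using a
competitor at scale $2t$ to produce one at scale $t$. Integrating and
telescoping then bounds the sum of the gains. The only nonelementary
result quoted in proving the bound is the Marcinkiewicz interpolation theorem,
in the form given by Stein and Weiss \cite{SW}.

Several of the ideas have a history. The balance between mass and energy comes
from \cite{fefferman} and \cite{LT}, and the reduction to restricted weak type
is the one used in \cite{GTT}. Local approximation by trigonometric
polynomials, paid for by a decrease of the $L^2$ error, goes back to
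\cite{carleson}. Telescoping a concave quantity over scales is the Bellman
function method (see \cite{NTV}), which Kova\v c \cite{kovac} applied to tiles
in a Walsh model. The idea of placing energy and mass in a single monotone
quantity was suggested to us by the matrix energies used for the triangular
Hilbert transform \cite{OAI}, whose dyadic model contains the Walsh analogue of
Carleson's operator \cite{KTZ}. To our knowledge, the two minimization problems
(\ref{B1}) and (\ref{B2}) below are new.

\section{Reduction to two inequalities}\label{s2}

We keep the notation of \cite{GTT}. Dyadic cubes are half-open, $c(J)$ denotes
the center of a cube $J$, and $\langle f,g\rangle=\int_{\rn} f\,\overline g$.
A \emph{tile} is a product $s=I_s\times\om_s$ of two dyadic cubes in $\rn$ with
$|I_s||\om_s|=1$. The $2^n$ dyadic children of $\om_s$, listed in the
lexicographic order of their centers, are $\om_{s(1)},\dots,\om_{s(2^n)}$.
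Write $e_\xi(x)=e^{2\pi i\xi\cdot x}$ and let $t_s$ be the side length of
$I_s$. Fix a Schwartz function $\phi$ with $\wh\phi$ supported in
$[-1/10,1/10]^n$, and set
$$
\phi_s(x)=|I_s|^{-\frac12}\,\phi\Big(\frac{x-c(I_s)}{t_s}\Big)\,
e_{c(\om_{s(1)})}(x).
$$
Thus $\wh{\phi_s}$ is supported in $\om_{s(1)}$. Given a set of tiles $D$, a
measurable function $N:\rn\to\rn$, and an integer $2\le r\le 2^n$, the dyadic
sum operator is
$$
\cd_r(f)=\sum_{s\in D}\langle f,\phi_s\rangle\,(\chi_{\om_{s(r)}}\circ N)\,\phi_s .
$$

\begin{theorem}\label{T}
For every $1<p<\infty$ there is a constant $C_{n,p}$, which does not depend on
$D$, $N$, or $r$, such that
\begin{equation}\label{main}
\|\cd_r(f)\|_{L^p(\rn)}\le C_{n,p}\|f\|_{L^p(\rn)},\qquad f\in L^p(\rn).
\end{equation}
If $D$ is infinite, the series defining $\cd_r(f)$ converges unconditionally in
$L^p$.
\end{theorem}

Constants $C,C_0,C_1,\dots$ depend only on $n$ and $\phi$. The letter $t$ always
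denotes a number in $2^{\mathbf Z}$, and $\cq_t$ is the set of dyadic cubes of
side length $1/t$. So $\om_s\in\cq_{t_s}$, and the children of a cube in $\cq_t$
belong to $\cq_{2t}$. Let $P_tu=w_t*u$, where
$$
w_t(x)=c_n\,t\,(t^2+|x|^2)^{-\frac{n+1}2},\qquad \wh{w_t}(\xi)=e^{-2\pi t|\xi|},
$$
is the Poisson kernel. It is positive, has integral one, and $P_tP_t=P_{2t}$.
For a bounded function $u$ put
$$
\al_s(u)=|I_s|^{-\frac12}|\langle u,\phi_s\rangle|,\qquad
[u]_s=\inf_{I_s}P_{2t_s}|u| .
$$
The formula for $w_t$ and the decay of $\phi$ give, for some $C_0\ge1$,
\begin{equation}\label{harnack}
[u]_s\le P_{2t_s}|u|\le C_0[u]_s\quad\text{on } I_s,\qquad\quad
\al_s(u)\le C[u]_s .
\end{equation}

Let $F,E$ be sets of finite positive measure, and let $|f|\le\chi_F$ and
$|g|\le\chi_E$. These functions remain fixed from now on. We write
$g_\om=g\,(\chi_\om\circ N)$ and
$$
a_s=\al_s(f),\qquad b_s=\al_s(g_{\om_{s(r)}}),\qquad m_s=[g_{\om_{s(r)}}]_s .
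$$
Note that $b_s\le Cm_s$ and $m_s\le1$. The term of $\langle\cd_r(f),g\rangle$
indexed by $s$ has modulus $|I_s|a_sb_s$. We shall prove that for finite $D$ and
all $1<p<\infty$,
\begin{equation}\label{restricted}
\sum_{s\in D}|I_s|\,a_sb_s\le C_{n,p}\,|F|^{\frac1p}|E|^{\frac1{p'}} .
\end{equation}

Let us see why this suffices. Let $T$ be the operator obtained by multiplying
the terms of $\cd_r$ by arbitrary unimodular constants. Taking $f=\chi_F$,
$E=\{|T\chi_F|>\sigma\}$, and $g=\chi_E\,T\chi_F/|T\chi_F|$ in
(\ref{restricted}) gives $\sigma|E|^{1/p}\le C_{n,p}|F|^{1/p}$. That is, $T$ is
of restricted weak type $(p,p)$ for all $1<p<\infty$. By \cite{SW}, a linear
operator of restricted weak types $(p_0,p_0)$ and $(p_1,p_1)$ is bounded on $L^p$
for $p_0<p<p_1$, with a norm controlled by the exponents and the two given
bounds. This proves (\ref{main}) for finite $D$. Since the unimodular constants
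are arbitrary, it also shows for any $D$ that the pairings of the terms of
$\cd_r(u)$ with $u'$ have absolute sum at most
$C_{n,p}\|u\|_{L^p}\|u'\|_{L^{p'}}$. Hence every subseries converges weakly in
$L^p$ and obeys (\ref{main}). Unconditional convergence in norm follows from the
Orlicz-Pettis theorem.

We call an integrable function $v\ge0$ a \emph{majorant} for a finite set of
tiles $S$ if $P_{2t_s}|g|\le P_{2t_s}v$ on $I_s$ for all $s\in S$. Estimate
(\ref{restricted}) rests on the following two inequalities, in which $v$ is any
majorant for $S$ and $\ka,\la,\tau>0$.

First, if $\la\le\max(\ka a_s^2,m_s)<2\la$ for all $s\in S$, then
\begin{equation}\label{first}
\sum_{s\in S}|I_s|\min(\ka a_s^2,m_s)\le C\big(\ka\|f\|_{L^2}^2+\|v\|_{L^1}\big).
\end{equation}

Second, if $\la\le m_s<2\la$ and $[f]_s\le\tau$ for all $s\in S$, then
\begin{equation}\label{second}
\sum_{s\in S}|I_s|\Big(\frac{a_s^2}{\tau^2}+\frac{b_s^2}{\la^2}\Big)
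\le \frac C\la\,\|v\|_{L^1}.
\end{equation}

Assuming these, we prove (\ref{restricted}). We may discard the tiles with
$a_s=0$, so that $0<[f]_s\le1$ for all $s\in D$. For $\tau=1,\frac12,\frac14,\dots$
let
$$
D_\tau=\{s\in D:\ \tau/2<[f]_s\le\tau\}.
$$
The function $\chi_E$ is a majorant for $D_\tau$. So is $2\chi_F/\tau$, because
$P_{2t_s}|g|\le1\le 2[f]_s/\tau$ for $s\in D_\tau$. Hence $D_\tau$ has a majorant
with integral
$$
L=\min\big(|E|,\,2|F|/\tau\big).
$$
Put $\ka=L/|F|$, and for $\la\in2^{\mathbf Z}$ let
$$
D_{\tau,\la}=\{s\in D_\tau:\ \la\le\max(\ka a_s^2,m_s)<2\la\}.
$$
Since $\ka a_s^2\le C\ka\tau^2\le 2C$ and $m_s\le1$, only values $\la\le C$
occur. We claim that
\begin{equation}\label{piece}
\sum_{s\in D_{\tau,\la}}|I_s|\,a_sb_s\le C\,L\,\min\big(\tau,\sqrt{\la/\ka}\,\big).
\end{equation}

By the choice of $\ka$, the right side of (\ref{first}) is at most $CL$. The
tiles of $D_{\tau,\la}$ with $m_s<\ka a_s^2$ therefore satisfy
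$\sum|I_s|b_s\le C\sum|I_s|m_s\le CL$. Each of them has
$a_s\le C\min(\tau,\sqrt{\la/\ka})$, so they obey (\ref{piece}). The remaining
tiles have $\ka a_s^2\le m_s$ and $\la\le m_s<2\la$. For these, (\ref{first}) and
(\ref{second}) give
$$
\sum|I_s|\,a_s^2\le CL\min\Big(\frac1\ka,\frac{\tau^2}{\la}\Big),\qquad
\sum|I_s|\,b_s^2\le CL\la ,
$$
and (\ref{piece}) follows from the Cauchy-Schwarz inequality.

Now let $\delta=1/(2pp')$, which is smaller than $1/2$, $1/p$, and $1/p'$. Using
$L^{1-\delta}\le|E|^{1/p'}(2|F|/\tau)^{1/p-\delta}$ we find
$$
L\min\big(\tau,\sqrt{\la/\ka}\,\big)\le \la^\delta\,\tau^{1-2\delta}\,|F|^\delta L^{1-\delta}
\le 2\,\la^\delta\,\tau^{\frac1{p'}-\delta}\,|F|^{\frac1p}|E|^{\frac1{p'}} .
$$
Summing over the dyadic numbers $\la\le C$ and $\tau\le1$ yields
(\ref{restricted}).

\section{The proof of inequality (\ref{first})}\label{s3}

Both inequalities use the next two lemmata. The first expresses the fact that
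$\phi_s$ oscillates relative to every frequency in $\om_{s(r)}$. It is proved in
section \ref{s5}.

\begin{lemma}\label{L1}
Let $s$ be a tile, $t=t_s$, $x\in I_s$, and $\xi\in\om_{s(r)}$. For every bounded
function $u$ and every $z\in\mathbf C$,
$$
\al_s(u)\le C_1\,P_t\big(|P_t(u\,\overline{e_\xi})-z|\big)(x).
$$
\end{lemma}

For a finite set of tiles $S$, write $S(x,t)=\{s\in S:\ t_s=t,\ x\in I_s\}$. The
tiles in $S(x,t)$ share their cube $I_s$, so their cubes $\om_s$ are distinct.

\begin{lemma}\label{L2}
Let $\ga_s\ge0$ for $s\in S$, and let $B_t\ge0$ be measurable functions such that
for all $x$ and $t$,
\begin{equation}\label{mono}
B_{2t}(x)\ge P_tB_t(x)+\sum_{s\in S(x,t)}\ga_s .
\end{equation}
If $V\ge0$ is integrable and $B_{2t_s}\le P_{2t_s}V$ on $I_s$ for all $s\in S$,
then $\sum_{s\in S}|I_s|\ga_s\le\|V\|_{L^1}$.
\end{lemma}

\begin{proof}
The functions $B_t'=\min(B_t,P_tV)$ also satisfy (\ref{mono}). Indeed, if
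$S(x,t)$ is nonempty then $B'_{2t}(x)=B_{2t}(x)$, and otherwise it is enough to
note that both $B_{2t}$ and $P_{2t}V$ are at least $P_tB_t'$. Integration in $x$
gives
$$
\sum_{s\in S,\ t_s=t}|I_s|\ga_s\le\int B'_{2t}-\int B'_t .
$$
The right side telescopes in $t$, and $0\le\int B_t'\le\|V\|_{L^1}$.
\end{proof}

We turn to (\ref{first}). Let $C_2=\sum_{j\in\mathbf Z^n}e^{-2\pi|j|}$ and
$A=C_1^2C_2\,\ka$. A pair $(\ch,h)$ is \emph{admissible at scale $t$} if $\ch$ is
a finite subset of $\cq_t$ and $h$ is a finite linear combination of exponentials
$e_\xi$ with $\xi\in\bigcup\ch$. Define
\begin{equation}\label{B1}
\begin{split}
J_t(\ch,h)&=\la\,\#\ch+\sum_{\om\in\cq_t\setminus\ch}P_t|g_\om|
+A\,P_t\big(|f-h|^2\big),\\
B_t(x)&=\inf\big\{J_t(\ch,h)(x):\ (\ch,h)\text{ admissible at scale }t\big\}.
\end{split}
\end{equation}
In words, we may buy frequency cubes at the price $\la$ each, and we then pay for
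the parts of $g$ and $f$ that these cubes fail to capture. As an infimum of
continuous functions, $B_t$ is measurable, and the pair $(\emptyset,0)$ shows
that $B_t\le P_t(|g|+A|f|^2)$. We will verify (\ref{mono}) with
$$
\ga_s=\min(\la,\ka a_s^2,m_s)\ge\tfrac12\min(\ka a_s^2,m_s).
$$
Lemma \ref{L2} with $V=v+A|f|^2$ then gives (\ref{first}).

Fix $x$, $t$, and a pair $(\ch,h)$ admissible at scale $2t$. Let
$\ch'\subset\cq_t$ consist of the parents of the cubes in $\ch$ together with the
cubes $\om_s$, $s\in S(x,t)$. Let
$$
S'=\{s\in S(x,t):\ \om_{s(1)}\notin\ch\}.
$$
For $s\in S'$, the function $\wh{\phi_s}$ vanishes at all frequencies of $h$, so
$\al_s(f-h)=a_s$. Put $\xi_s=c(\om_{s(r)})$ and
$z_s=P_t((f-h)\,\overline{e_{\xi_s}})$. Lemma \ref{L1} with $z=0$ and the
Cauchy-Schwarz inequality give
\begin{equation}\label{zs}
a_s^2\le C_1^2\,P_t\big(|z_s|^2\big)(x),\qquad s\in S'.
\end{equation}

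For $y\in\rn$, consider the Hilbert space $L^2(w_t(y-\cdot))$, with norm
$\|\cdot\|_y$. In this space $z_s(y)$ is the inner product of $f-h$ with
$e_{\xi_s}$, and the inner product of $e_{\xi_s}$ with $e_{\xi_{s'}}$ has modulus
$e^{-2\pi t|\xi_s-\xi_{s'}|}$. The points $t\xi_s$ are distinct and differ by
elements of $\mathbf Z^n$, so this Gram matrix has norm at most $C_2$ by Schur's
test. Expanding the square, we see that
$h_y=h+C_2^{-1}\sum_{s\in S'}z_s(y)e_{\xi_s}$ satisfies
$$
\|f-h_y\|_y^2\le\|f-h\|_y^2-C_2^{-1}\sum_{s\in S'}|z_s(y)|^2 .
$$
The pair $(\ch',h_y)$ is admissible at scale $t$, and consequently
$$
B_t(y)\le J_t(\ch',h)(y)-C_1^2\ka\sum_{s\in S'}|z_s(y)|^2 .
$$
Apply $P_t$ at the point $x$ and use (\ref{zs}). This gives
$$
P_tB_t(x)\le\la\,\#\ch'+\sum_{\om\in\cq_t\setminus\ch'}P_{2t}|g_\om|(x)
+A\,P_{2t}\big(|f-h|^2\big)(x)-\sum_{s\in S'}\ka a_s^2 .
$$

We compare this with $J_{2t}(\ch,h)(x)$. For $\om'\in\cq_{2t}$, let $d(\om')=\la$
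if $\om'\in\ch$, and let $d(\om')=P_{2t}|g_{\om'}|(x)$ otherwise. The terms
containing $f-h$ cancel. So do the terms of each $\om\in\cq_t\setminus\ch'$ and of
its children, none of which lies in $\ch$. We are left with
$$
J_{2t}(\ch,h)(x)-P_tB_t(x)\ge
\sum_{\om\in\ch'}\Big(\sum_{\om'\text{ child of }\om}d(\om')-\la\Big)
+\sum_{s\in S'}\ka a_s^2 .
$$
A cube $\om\in\ch'$ that is not one of the $\om_s$, $s\in S(x,t)$, has a child in
$\ch$, so its contribution is nonnegative. Suppose that $\om=\om_s$ with
$s\in S(x,t)$. Then $d(\om_{s(r)})\ge\min(\la,m_s)$. Moreover, either
$d(\om_{s(1)})=\la$, or $s\in S'$ and the last sum contains $\ka a_s^2$. The total
contribution of $s$ is thus at least
$$
\min(\la,m_s)+\min(\la,\ka a_s^2)-\la=\ga_s ,
$$
where the equality holds because one of the two minima is $\la$. Taking the
infimum over $(\ch,h)$ proves (\ref{mono}), and with it (\ref{first}).

\section{The proof of inequality (\ref{second})}\label{s4}

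The two terms in (\ref{second}) are handled by the same argument. For dyadic
cubes $\om$, set $\rho_\om=2|g_\om|/\la$, and let
$$
\text{either}\quad u_\om=\frac f{C_0\tau}\ \text{ for all }\om,
\qquad\text{or}\quad u_\om=\frac{g_\om}{2C_0\la}\ \text{ for all }\om .
$$
In both cases, (\ref{harnack}) and the hypotheses on $S$ give
\begin{gather}
2|u_\om-u_{\om'}|\le\rho_\om-\rho_{\om'}\quad\text{if $\om'$ is a child of $\om$},
\label{H1}\\
P_{2t_s}|u_{\om_{s(r)}}|\le1\quad\text{and}\quad P_{2t_s}\rho_{\om_{s(r)}}\ge2
\quad\text{on $I_s$, for }s\in S.\label{H2}
\end{gather}
Let $\ga_s=(4C_1)^{-2}\al_s(u_{\om_{s(r)}})^2$. It suffices to show that
$\sum_{s\in S}|I_s|\ga_s\le2\|v\|_{L^1}/\la$.

Let $\beta(z)=\sqrt{1+|z|^2}$ for $z\in\mathbf C$. For bounded $u$ and $\xi\in\rn$
define the function
$$
Z_t(u,\xi)=1+P_t|u|-\beta\big(P_t(u\,\overline{e_\xi})\big).
$$
Since $1\le\beta(z)\le1+|z|$ and $\beta$ has Lipschitz constant $1$,
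\begin{equation}\label{Z}
0\le Z_t(u,\xi)\le P_t|u|,\qquad |Z_t(u,\xi)-Z_t(u',\xi)|\le2P_t|u-u'| .
\end{equation}
The next lemma is a quantitative form of Jensen's inequality. It too is proved in
section \ref{s5}.

\begin{lemma}\label{L3}
We always have $Z_{2t}(u,\xi)\ge P_tZ_t(u,\xi)$. If $s$ is a tile, $t=t_s$,
$x\in I_s$, $\xi\in\om_{s(r)}$, and $P_{2t}|u|(x)\le1$, then
$$
Z_{2t}(u,\xi)(x)\ge P_tZ_t(u,\xi)(x)+(4C_1)^{-2}\al_s(u)^2 .
$$
\end{lemma}

For $\om\in\cq_t$ we define
\begin{equation}\label{B2}
K_\om=\min\Big\{P_t\rho_\om,\ \ 2,\ \ 1+\inf_{\xi\in\om}Z_t(u_\om,\xi)\Big\},
\qquad B_t=\sum_{\om\in\cq_t}K_\om .
\end{equation}
These functions are measurable, and $0\le B_t\le2P_t|g|/\la$. By Lemma \ref{L2}
with $V=2v/\la$, we only have to verify (\ref{mono}). Fix $x$ and $\om\in\cq_t$.
Put $\ga=\ga_s$ if $\om=\om_s$ for some $s\in S(x,t)$, and $\ga=0$ otherwise. We
claim that
\begin{equation}\label{local}
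P_tK_\om(x)+\ga\le\sum_{\om'\text{ child of }\om}K_{\om'}(x).
\end{equation}
Summing (\ref{local}) over $\om\in\cq_t$ gives (\ref{mono}).

Suppose first that, for some child $\om'$, the minimum defining $K_{\om'}(x)$ is
attained by its third entry. If $\om=\om_s$ with $s\in S(x,t)$, then (\ref{H2})
and (\ref{Z}) show that this happens for $\om'=\om_{s(r)}$, and we choose that
child. Let $\xi\in\om'$. By (\ref{H1}) and (\ref{Z}), at every point of $\rn$,
$$
K_\om\le1+\min\{1,Z_t(u_\om,\xi)\}
\le1+Z_t(u_{\om'},\xi)+\min\{1,P_t(\rho_\om-\rho_{\om'})\}.
$$
Apply $P_t$ at $x$ and use Lemma \ref{L3}. With $\om''$ running over the other
children of $\om$, we obtain
$$
P_tK_\om(x)+\ga\le1+Z_{2t}(u_{\om'},\xi)(x)
+\min\Big\{1,\sum_{\om''}P_{2t}\rho_{\om''}(x)\Big\}.
$$
Since $K_{\om''}\ge\min\{1,P_{2t}\rho_{\om''}\}$, the last term is at most
$\sum_{\om''}K_{\om''}(x)$. Taking the infimum over $\xi\in\om'$ gives
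(\ref{local}).

In the remaining case $\ga=0$, and $K_{\om'}(x)=\min\{2,P_{2t}\rho_{\om'}(x)\}$ for
every child $\om'$. Then
$$
P_tK_\om(x)\le\min\{2,P_{2t}\rho_\om(x)\}\le\sum_{\om'}K_{\om'}(x).
$$
This proves (\ref{local}), and hence (\ref{second}).

\section{The proofs of Lemmata \ref{L1} and \ref{L3}}\label{s5}

\begin{proof}[Proof of Lemma \ref{L1}]
Let $\zeta=t\,(c(\om_{s(1)})-\xi)$. As $\xi$ lies in $\om_s$ but not in
$\om_{s(1)}$, we have $\frac14\le|\zeta|_\infty\le\frac34$. Define $\theta$ by
$$
\wh\theta(\eta)=e^{2\pi|\eta|}\,\wh\phi(\eta-\zeta).
$$
This function is supported in $\frac3{20}\le|\eta|_\infty\le1$, where
$e^{2\pi|\eta|}$ is smooth, so each of its derivatives is bounded uniformly in
$\zeta$. Therefore
$$
P_1\theta=\phi\,e_\zeta,\qquad\int\theta=0,\qquad|\theta(y)|\le C(1+|y|)^{-n-1}.
$$
Put $\theta_s(y)=t^{-n}\theta((y-c(I_s))/t)$. Then
$|I_s|^{-1/2}\phi_s\,\overline{e_\xi}$ is a unimodular constant times
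$P_t\theta_s$, and so
$$
\al_s(u)=|\langle u\,\overline{e_\xi},P_t\theta_s\rangle|
=|\langle P_t(u\,\overline{e_\xi})-z,\theta_s\rangle| .
$$
The lemma follows, because $|\theta_s(y)|\le C_1w_t(x-y)$ whenever $x\in I_s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L3}]
Let $H=P_t(u\,\overline{e_\xi})$, $z=P_tH(x)$, and $M=P_t(\beta(H))(x)$. Then
$$
Z_{2t}(u,\xi)(x)-P_tZ_t(u,\xi)(x)=M-\beta(z),
$$
which is nonnegative because $\beta$ is convex. For any $z'\in\mathbf C$ we have
$$
\beta(z')^2\beta(z)^2-(1+\operatorname{Re}z'\overline z)^2
=|z'-z|^2+(\operatorname{Im}z'\overline z)^2 .
$$
Factoring the left side gives
$$
\beta(z')\beta(z)-1-\operatorname{Re}z'\overline z\ge
\frac{|z'-z|^2}{2\beta(z')\beta(z)} .
$$
Take $z'=H(y)$, integrate against $w_t(x-y)\,dy$, and apply the Cauchy-Schwarz
inequality:
$$
\beta(z)\big(M-\beta(z)\big)\ge
\frac1{2\beta(z)}P_t\Big(\frac{|H-z|^2}{\beta(H)}\Big)(x)
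\ge\frac{\big(P_t(|H-z|)(x)\big)^2}{2\beta(z)M}.
$$
Under the additional hypotheses, $\beta(z)\le M\le1+P_{2t}|u|(x)\le2$, and
$P_t(|H-z|)(x)\ge\al_s(u)/C_1$ by Lemma \ref{L1}. Hence
$M-\beta(z)\ge(4C_1)^{-2}\al_s(u)^2$.
\end{proof}

The proof of Theorem \ref{T} is now complete.

\section{Applications}\label{s6}

When $n=1$, the averaging over translations, dilations, and modulations in
\cite{LT} passes from (\ref{main}) to the $L^p$ boundedness of $\mathcal C$, just
as in \cite{GTT}. We thus obtain the Carleson-Hunt theorem.

Estimate (\ref{piece}) also contains the exponential decay at large heights that
was proved for $\cd_r(\chi_F)$ in \cite{GTT}, following Hunt \cite{hunt} and
Sj\"olin \cite{sjolin}.

\begin{proposition}
There is a constant $C_3$ such that, for $|f|\le\chi_F$ and $\sigma>C_3$,
$$
\big|\{|\cd_r(f)|>\sigma\}\big|\le e^{1-\sigma/C_3}\,|F| .
$$
\end{proposition}

\begin{proof}
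If $0<|E|\le|F|$, then $L=|E|$ and $\ka=|E|/|F|$ for every $\tau$. The sum of the
right side of (\ref{piece}) over $\la\le C$ is at most
$C|E|\,\tau\big(1+\log\frac1{\ka\tau^2}\big)$. Summing over $\tau$ and taking the
supremum over $g$, we get
$$
\int_E|\cd_r(f)|\le C_3|E|\Big(1+\log\frac{|F|}{|E|}\Big)
$$
for finite $D$, and then for all $D$ by Theorem \ref{T}. For $\sigma>C_3$, this
shows that the set $\{|\cd_r(f)|>\sigma\}$ has no subset of measure $|F|$. If the
set is not null, we may therefore take it as $E$, and the claim follows.
\end{proof}

The companion estimate of \cite{GTT} at small heights, and its consequences near
$L^1$, go beyond Theorem \ref{T} and are not reproved here.

\end{document}
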